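\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\tX}{\widetilde X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\id}{\operatorname{id}}

\title{Finitely dominated H-spaces are finite}
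\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove the conjecture that the Wall finiteness obstruction of every connected finitely dominated H-space vanishes. This was known for loop spaces. The proof shows that, at each prime, the equivariant chain complex of such a space fibers over a lens space. We also show that an H-space with finite fundamental group and rank at least two has a simple homotopy type that is canonical up to $SK_1$, and that a finitely dominated H-space is homotopy equivalent to a closed topological manifold whenever the $2$-primary torsion of its fundamental group is cyclic.
\end{abstract}
{\small\tableofcontents}
\setcounter{section}{-1}

\section{Introduction}
Let $X$ be a connected space that is a homotopy retract of a finite complex, and put $\pi=\pi_1X$. One would like to know whether $X$ itself has the homotopy type of a finite complex. By a theorem of Wall \cite{Wall65}, this happens exactly when a class
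\[
w(X)\in\widetilde K_0(\Z\pi)
\]
vanishes. In the language of assembly maps, $w(X)$ obstructs lifting the K-theory class of the constant parametrized spectrum on $X$ along assembly, and Whitehead torsion compares two such lifts. For a compact ANR, Bartels and Nikolaus produce a lift from the local geometry of the space, and Harr \cite{Harr} represents the torsion of a homotopy equivalence by an object in the kernel of their assembly functor.

An H-space comes with no local geometry, only with a product that has a unit up to homotopy. It has nevertheless long been conjectured that such a product forces $w(X)$ to vanish. The question goes back to Mislin's work on nilpotent spaces in the 1970s; see \cite{Mislin76,Mislin95,Notbohm}. We prove this conjecture.

\begin{mainthm}\label{A}
Every connected finitely dominated H-space is homotopy equivalent to a finite complex.
\end{mainthm}

No associativity is assumed. Since a nilpotent space with finitely generated total homology is finitely dominated \cite{Mislin76}, it follows that a connected H-space of CW type is finite if and only if $\bigoplus_iH_i(X;\Z)$ is finitely generated.

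The proof also controls Whitehead torsion, and through it the question of which H-spaces are manifolds. Recall that the \emph{rank} of $X$ is the number of generators of the exterior algebra $H^*(X;\Q)$.

\begin{mainthm}\label{B}
Let $X$ be a connected finitely dominated H-space.
\begin{enumerate}[label=(\roman*)]
\item If $\pi$ is finite and the rank is at least two, then $X$ is homotopy equivalent to a finite complex that is \emph{balanced} (Definition~\ref{balanced}). The Whitehead torsion of any homotopy equivalence between balanced models of $X$ lies in the finite group $SK_1(\Z\pi)$. In particular, such an equivalence is simple if $\pi$ is cyclic.
\item If the $2$-primary torsion subgroup of $\pi$ is cyclic, then $X$ is homotopy equivalent to a closed topological manifold.
\end{enumerate}
\end{mainthm}

We do not settle the manifold question when the $2$-primary torsion is not cyclic.

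As in \cite{Harr}, we work with objects rather than with their K-theory classes. Both theorems come from the following decomposition of the chain complex of the universal cover $\tX$.

\begin{mainthm}\label{C}
Let $X$ be a noncontractible, connected, finitely dominated H-space with finite fundamental group $\pi$, and let $p$ be a prime. There are an odd-dimensional lens space or sphere $L$, a local system $\cF$ of perfect $\Zp\pi$-complexes on $L$, and an equivalence of $\Zp\pi$-complexes
\[
C_*(L;\cF)\simeq C_*(\tX;\Zp).
\]
\end{mainthm}

The example to keep in mind is the bundle $SU(3)\to PU(4)\to S^7/C_4$. In general we do not obtain a map from $X$ to $L$, only its effect on chains. To construct it we need an Euler class on $X$ that vanishes integrally, and this is supplied by the last of our main results.

\begin{mainthm}\label{D}
Let $X$ be a connected finitely dominated H-space with finite fundamental group, and let $h$ be a power of $p$. If $y^h$ is divisible by $p$ for every $y\in H^2(X;\Zp)$, then $y^h=0$ for every such $y$.
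\end{mainthm}

\subsection{Earlier work}
Finitely dominated nilpotent spaces need not be finite, although their obstructions are much restricted by the work of Mislin and Mislin--Varadarajan \cite{Mislin76,MV}. Notbohm \cite{Notbohm} proved Theorem~\ref{A} for loop spaces, using the theory of $p$-compact groups. Bauer, Kitchloo, Notbohm and Pedersen \cite{BKNP} went on to prove that finite loop spaces are smooth manifolds. These arguments rely on a classifying space, which a general H-space does not have. For H-spaces already known to be finite, Cappell and Weinberger \cite{CW} proved the conclusion of Theorem~\ref{B}(ii) when $\pi$ is an odd $p$-group, or is infinite with cyclic $2$-torsion.

Several of our tools are classical. Comparing local Reidemeister torsions is the standard way to compute the obstruction of a nilpotent space. The relation in Lemma~\ref{clifford} is a chain-level, parametrized form of an argument of Gottlieb \cite{Gottlieb}. Lemmas~\ref{circle} and~\ref{dghopf} are versions of results of Browder \cite{Browder59,Browder63a}, which we prove in the form we need. For projective unitary groups, Theorem~\ref{D} follows from the calculations of Baum and Browder \cite{BB}. The one deep input to Theorem~\ref{A} is the loop space theorem of Lin and Kane.

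\subsection{Plan of the paper}
In Section~\ref{sec:euler} we prove Theorem~\ref{D} and use it to construct, at each prime, a sphere bundle over $X$ together with a dual pair of odd-degree classes. In Section~\ref{sec:wall} we turn these classes into Theorem~\ref{C}, and then compare the resulting trivializations at the different primes to obtain Theorem~\ref{A}. Section~\ref{sec:manifolds} contains the proof of Theorem~\ref{B}.

\section{Conventions}\label{sec:conv}
\begin{itemize}
\item H-spaces are connected and of CW type, and we take the unit to be strict. If $X$ is a finitely dominated H-space, then multiplication gives an equivalence $T^k\times X'\simeq X$, where $X'$ is the cover corresponding to the torsion subgroup of $\pi_1X$. The space $X'$ is again a finitely dominated H-space.
\item From now on, $X$ is a finitely dominated H-space whose fundamental group $\pi$ is \emph{finite}, unless we say otherwise. The group $\pi$ is abelian. The cover $\tX$ is a simply connected finite H-space, and its product satisfies $(gu)\cdot v=g(u\cdot v)=u\cdot(gv)$ for $g\in\pi$. In particular $\pi$ acts trivially on $H_*(\tX)$.
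\item A class $a\in H_*(\tX)$ is \emph{primitive} if $\Delta_*a=a\times1+1\times a$. For a cohomology class $\gamma$ on $X$ we write $\bar\mu\gamma=\mu^*\gamma-\gamma\times1-1\times\gamma$, where $\mu$ is the product, and call $\gamma$ primitive if $\bar\mu\gamma=0$. The group $H^2(X;\Z)$ is the character group of $\pi$, and its elements are primitive.
\item A \emph{Hopf algebra} is a finite-dimensional connected graded Hopf algebra over $\Fp$ whose product is associative and graded commutative. The coproduct need not be coassociative. We use the following standard facts \cite{MM,Kane88}.
\begin{enumerate}[label=(H\arabic*)]
\item A Hopf algebra is free over each Hopf subalgebra. An even primitive $\kappa$ generates a Hopf subalgebra $\Fp[\kappa]/(\kappa^m)$, with $m$ a power of $p$.
\item A Hopf algebra generated by odd elements of square zero is an exterior algebra on odd generators.
\item A decomposable primitive is a $p$-th power. If the Hopf algebra is primitively generated, it is the $p$-th power of a primitive.
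\item A Hopf algebra is primitively generated if and only if its dual is associative and commutative and has vanishing $p$-th powers in positive degrees. In that case it is free over the subalgebra generated by the even primitives, on the square-free monomials in a basis of the odd primitives.
\end{enumerate}
\item $\Perf(R)$ is the stable $\infty$-category of perfect $R$-complexes, and $K(R)$ is its K-theory. For a finite complex $L$ and $\cF\in\Fun(L,\Perf(R))$ we write $L_\sharp\cF=C_*(L;\cF)$ for the colimit.
\item A \emph{trivialization} of $P\in\Perf(R)$ is a homotopy class of paths from $[P]$ to $0$ in $K(R)$. For commutative $R$, it determines a generator of the invertible module $\det P$ of \cite{KM}, compatibly with base change. An acyclic complex has a canonical trivialization.
\end{itemize}

\section{Euler classes on H-spaces}\label{sec:euler}
Fix a prime $p$. In this section cohomology has coefficients in $\Fp$ unless others are displayed, and $\beta$ is the Bockstein.

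\subsection{The loop space theorem}
We import two results about simply connected finite H-spaces.

\begin{thm}[Lin, Kane]\label{LK}
Let $Y$ be a simply connected finite H-space.
\begin{enumerate}[label=(\roman*)]
\item $H_*(\Omega Y;\Z)$ is torsion-free, and hence concentrated in even degrees.
\item If $p$ is odd, the indecomposables of $H^*(Y)$ satisfy $Q^{\mathrm{even}}=\sum_{n\geq1}\beta P^nQ^{2n+1}$. If $p=2$, then $Q^{\mathrm{even}}=0$.
\end{enumerate}
\end{thm}

At odd primes this is due to Lin \cite{Lin76}. At $p=2$ it is due to Lin \cite{Lin82} when the mod $2$ homology is associative, and to Kane \cite{Kane86} in general.

\begin{fact}[{\cite{Browder63a,Clark}}]\label{suspension}
For $Y$ as above, the cohomology suspension $QH^n(Y)\to H^{n-1}(\Omega Y)$ is injective when $n$ is odd.
\end{fact}

By Theorem~\ref{LK}(i), the lowest nonzero reduced homology group of $\tX$, if there is one, is free and lies in an odd degree $\geq3$. In particular $\tX$ is $2$-connected.

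\subsection{Circle bundles}
Choose a basis $y_1,\dots,y_s$ of the $p$-primary part of $H^2(X;\Z)$, corresponding to a decomposition into cyclic groups. Let $X_i=\tX\times_\pi T^i$, where $\pi$ acts on $T^i$ through the first $i$ of these characters. Then $X_i$ is an H-space, and it is the circle bundle over $X_{i-1}$ with Euler class $y_i$. The last one splits as $T^s\times X''$, where $X''$ is the quotient of $\tX$ by the prime-to-$p$ part of $\pi$. Thus $H^*(X_s)\cong H^*(T^s)\otimes H^*(\tX)$.

\begin{lem}\label{circle}
\begin{enumerate}[label=(\roman*)]
\item The algebra $H^*(X)$ is generated by odd elements, by the classes $y_i$, and by elements in the image of $\beta$.
\item Suppose $s\geq1$, and let $h$ be the height of $y_1$ in $H^*(X)$. If $e\in H^{2h-1}(X_1)$ has fiber integral a nonzero multiple of $y_1^{h-1}$, then the restriction of $e$ to $\tX$ is indecomposable.
\end{enumerate}
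\end{lem}

\begin{proof}
The classes $y_i$ are linearly independent modulo $p$, so the Gysin sequence shows that $y_i$ is a nonzero primitive in $H^2(X_{i-1})$. Its height $m$ is therefore a power of $p$, and $m>1$. Put $A=H^*(X_{i-1})/(y_i)$ and $B=H^*(X_i)$. By (H1) and the Gysin sequence,
\[
B=A\oplus Ae,\qquad |e|=2m-1,
\]
where $e$ is any class with fiber integral $y_i^{m-1}$. Write elements of $B$ as $b=b_0+b_1e$, and put $v=(e^2)_0$. If $b$ is decomposable, then multiplying out gives
\begin{equation}\label{dec}
b_1\in A^+,\qquad b_0\in(A^+)^2+\Fp v .
\end{equation}
If $w\in B$ has degree different from $|e|$, then $w_1\in A^+$, and so
\begin{equation}\label{bock}
(\beta w)_0=\beta w_0\pm w_1(\beta e)_0\in\beta A+(A^+)^2 .
\end{equation}
For odd $p$ we have $v=0$. For $p=2$ we have $e^2=\beta\,\mathrm{Sq}^{2m-2}e$, so $v\in\beta A+(A^+)^2$ by \eqref{bock}.

By \eqref{dec}, the class $e$ is indecomposable in $B$. Also by \eqref{dec}, an odd indecomposable of $H^*(X_{i-1})$ remains indecomposable in $B$, since $v$ has even degree. So the class in (ii) is indecomposable in $H^*(X_s)$. Its degree is greater than one, so it is indecomposable in $H^*(\tX)$. This proves (ii).

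For (i), consider the following property.
\begin{itemize}
\item[$(*)$] Each class of degree $2t>2$ is the sum of a decomposable class and a class in the image of $\beta$. If $t$ is a power of $p$, it is decomposable.
\end{itemize}
It holds for $X_s$ by Theorem~\ref{LK}(ii), because $np+1$ is never a power of $p$ for $n\geq1$. Suppose it holds for $X_i$, and let $c\in H^{2t}(X_{i-1})$ with $t>1$. In $B$ write $c=\beta w+b$ with $b$ decomposable, taking $w=0$ if $t$ is a power of $p$. In particular $w=0$ if $2t-1=|e|$. By \eqref{dec} and \eqref{bock}, the image of $c$ in $A$ lies in $\beta A+(A^+)^2$. If $t$ is a power of $p$, it lies in $(A^+)^2$: indeed $v$ is zero unless $p=2$, and its degree $2(2m-1)$ is not a power of $2$. Multiples of $y_i$ in degree $2t$ are decomposable, so $(*)$ holds for $X_{i-1}$.

Hence $(*)$ holds for $X$. Finally, $H^2(X)=H^2(\pi)$ is spanned by the $y_i$ and by products of classes of degree one.
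\end{proof}

\subsection{The Bockstein spectral sequence}
Let $E_r$, $r\geq1$, be the mod $p$ Bockstein spectral sequence of $X$. It is a spectral sequence of Hopf algebras \cite{Browder61}. A class $\gamma\in H^*(X;\Zp)$ has an image in every $E_r$, and
\begin{equation}\label{kernel}
\gamma=0\text{ in }E_r\iff p^{r-1}\gamma\in p^rH^*(X;\Zp).
\end{equation}
The same holds for $X\times X$. We want to show that, from $E_2$ onwards, all even generators come from the fundamental group.

\begin{lem}\label{dghopf}
Let $(E,d)$ be a differential Hopf algebra. Let $T\subset E$ be a subalgebra of even cycles that contains the squares of all odd elements. If $E$ is generated by $T$ and odd elements, then $H(E)$ is generated by the image of $T$ and odd elements.
\end{lem}

\begin{proof}
Filter $E$ by the powers of its augmentation ideal. We obtain a spectral sequence of Hopf algebras $A_0,A_1,\dots$ that starts at $\operatorname{gr}E$ and converges to $H(E)$. The first term is primitively generated. The criterion in (H4) passes to homology, so every term is primitively generated.

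We claim that every even primitive of $A_k$ is represented by an element of $T$. It suffices to show that $A_k$ is generated by odd elements and by even primitives represented in $T$. Indeed, (H3) then gives the claim by induction on the degree, because $T$ contains the $p$-th powers of its own elements and the squares of odd elements. This generation statement is clear for $A_0$.

Suppose the claim holds for $A_k$. Let $B$ be the subalgebra generated by the even primitives, and let $x_1,\dots,x_g$ be a basis of the odd primitives. The differential vanishes on $B$, and $\kappa_i=dx_i$ is a primitive of $B$. By (H4), the differential Hopf subalgebra $B_i$ generated by $B$ and $x_1,\dots,x_i$ is the cone of multiplication by $\kappa_i$ on $B_{i-1}$. By (H1), $H(B_{i-1})$ is free over $\Fp[\kappa_i]/(\kappa_i^m)$ for some $m\geq1$. Hence the kernel of $\kappa_i$ on $H(B_{i-1})$ is generated by $\kappa_i^{m-1}$. So $H(B_i)$ is generated as an $H(B_{i-1})$-module by $1$ and one odd class. It follows that $A_{k+1}=H(B_g)$ is generated by the image of $B$ and odd elements. This proves the claim for $A_{k+1}$.

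Thus $\operatorname{gr}H(E)$ is generated by odd classes and classes represented in $T$, and the lemma follows.
\end{proof}

Let $S_r\subset E_r$ be the Hopf subalgebra generated by the image of $H^2(X;\Zp)$.

\begin{prop}\label{structure}
Let $r\geq2$, and let $j$ be a power of $p$.
\begin{enumerate}[label=(\roman*)]
\item Every primitive of $E_r$ of degree $2j$ has the form $y^j$ with $y\in H^2(X;\Zp)$.
\item Let $Y\in S_r$ be a primitive of positive degree. If some $\gamma\in E_r$ satisfies
\[
\bar\mu\gamma=\sum_{0<i<p}c_i\,Y^i\otimes Y^{p-i}\qquad\text{with }c_1\neq0,
\]
then $Y=0$.
\end{enumerate}
\end{prop}

\begin{proof}
For $p=2$ and $x\in H^n(X)$ with $n$ odd, we have $x^2=\beta\,\mathrm{Sq}^{n-1}x$. So at every prime, odd elements of $E_r$ have square zero for $r\geq2$. By Lemma~\ref{circle}(i), we may apply Lemma~\ref{dghopf} to $E_1$, with $T$ generated by the $y_i$ and the even classes in the image of $\beta$. We then apply it to each later term with $T=S_r$. The conclusion is that $E_r$ is generated by $S_r$ and odd elements for all $r\geq2$. By (H1) and (H2), as an algebra,
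\[
E_r\cong S_r\otimes\Lambda(\text{odd generators}).
\]
The ideal $I$ generated by the odd elements is a Hopf ideal, and $S_r\to E_r/I$ is an isomorphism. All $p$-th powers in $E_r$ lie in $S_r$.

Let $\gamma$ be an even primitive. After subtracting a primitive of $S_r$ of degree two, we may suppose that it is decomposable. By (H3) it is then a $p$-th power, so it lies in $S_r$. Since $S_r$ is generated by primitives of degree two, repeated use of (H3) gives (i).

For (ii), pass to $E_r/I=S_r$. If $Y\neq0$, choose $v$ in the dual of $S_r$ with $\langle v,Y\rangle=1$. Then
\[
\langle v^p,\gamma\rangle=c_1\langle v,Y\rangle\langle v^{p-1},Y^{p-1}\rangle=c_1\,(p-1)!\neq0 ,
\]
which contradicts (H4).
\end{proof}

\subsection{Proof of Theorem~\ref{D}}
\begin{proof}[Proof of Theorem~\ref{D}]
Let $h_r$ be the least power of $p$ such that $y^{h_r}=0$ in $E_r$ for all $y\in H^2(X;\Zp)$. We first show that
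\begin{equation}\label{drop}
h_{r+1}\leq h_r/p\qquad\text{if }h_r>1 .
\end{equation}
Put $j=h_r$. By \eqref{kernel} we can write $p^{r-1}y^j=p^r\gamma$. Applying $\bar\mu$ shows that
\[
\bar\mu\gamma-\sum_{0<i<j}\frac1p\binom ji\,y^i\times y^{j-i}
\]
is killed by $p^r$. It therefore vanishes in $E_{r+1}\otimes E_{r+1}$. The coefficient $\frac1p\binom ji$ is nonzero modulo $p$ exactly when $j/p$ divides $i$. So Proposition~\ref{structure}(ii) applies to $Y=y^{j/p}$, and \eqref{drop} follows.

We now show by descending induction on $r$ that
\[
p^{r-1}y^{h_r}=0\quad\text{in }H^*(X;\Zp)\text{ for all }y.
\]
For large $r$ this holds because $y$ is torsion. For the inductive step, put $j=h_r$ and $\kappa=p^{r-1}y^j$. Then
\[
\bar\mu\kappa=\sum_{0<i<j}p^{r-1}\binom ji\,y^i\times y^{j-i}.
\]
In each term the binomial coefficient is divisible by $p$, and one of the exponents is at least $j/2\geq h_{r+1}$, by \eqref{drop}. The inductive hypothesis shows that $\bar\mu\kappa=0$.

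Suppose $\kappa\neq0$. By \eqref{kernel}, $\kappa$ is divisible by $p^r$. Write $\kappa=p^t\gamma$ with $t\geq r$ as large as possible. By \eqref{kernel} again, the image of $\gamma$ in $E_{t+1}$ is nonzero, and it is primitive because $p^t\bar\mu\gamma=0$. By Proposition~\ref{structure}(i) this image is $(y')^j$ for some $y'$. But $(y')^j$ is already zero in $E_r$. This contradiction completes the induction.

The case $r=1$ gives $y^{h_1}=0$. Since $h\geq h_1$, the theorem follows.
\end{proof}

\subsection{Splitting data}
Let $V$ be the sum of $m\geq2$ copies of a character $\pi\to U(1)$, and let $H$ be the kernel of that character. Put
\[
N=2m-1,\qquad E=\tX\times_\pi S(V),\qquad L=S(V)/\pi .
\]
Then $E\to X$ is an $S^N$-bundle, and $E\to L$ is a bundle with fiber $\tX/H$. The space $L$ is a lens space or a sphere. A point of $S(V)$ gives a map $\t X\to E$.

\begin{defn}
A \emph{splitting datum} at $p$ consists of a representation $V$ as above, a class $\zeta\in H^N(E;\Zp)$ that restricts to a generator on the fibers of $E\to X$, and a primitive class $a\in H_N(\tX;\Zp)$ with $\langle\zeta,a\rangle=1$.
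\end{defn}

\begin{prop}\label{datum}
If $X$ is not contractible, it has a splitting datum at every prime.
\end{prop}

\begin{proof}
The cover $\tX$ is not contractible, since a nontrivial finite group has no finitely dominated classifying space.

Suppose first that $p$ does not divide $|\pi|$. Let $H_N(\tX;\Z)$ be the lowest nonzero reduced homology group. It is free, $N\geq3$ is odd, and all its elements are primitive. Let $a$ be a basis element. Since $H^N(X;\Zp)=H^N(\tX;\Zp)$, there is a class $x$ on $X$ with $\langle x,a\rangle=1$. Take $V$ trivial, so that $E=X\times S^N$, and let $\zeta$ be the sum of $x$ and a generator of $H^N(S^N)$.

Now suppose that $p$ divides $|\pi|$. Order the $y_i$ so that $y_1$ has the greatest height $h$ in $H^*(X)$. The Frobenius is additive, so $y^h$ vanishes modulo $p$ for every $y$. By Theorem~\ref{D}, we have $y_1^h=0$ in $H^*(X;\Zp)$. Let $V$ be the sum of $h$ copies of the character $y_1$. Its Euler class vanishes on $X$, so the Gysin sequence provides a class $\zeta$ whose coboundary is the Thom class of $V$.

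The first summand of $V$ gives an inclusion $X_1\subset E$. The Thom class of $V$ restricts to $y_1^{h-1}$ times the Thom class of that summand. So the restriction of $\zeta$ to $X_1$ has fiber integral $\pm y_1^{h-1}$. By Lemma~\ref{circle}(ii), the restriction $z$ of $\zeta$ to $\tX$ is indecomposable modulo $p$.

By Fact~\ref{suspension}, the suspension of $z$ pairs nontrivially with a class in $H_{N-1}(\Omega\tX;\Fp)$. By Theorem~\ref{LK}(i), this class lifts to integral homology. The homology suspension $a\in H_N(\tX;\Z)$ of a lift is primitive, since it comes from $\Sigma\Omega\tX$, and $\langle z,a\rangle$ is prime to $p$. Rescale $a$ so that this number is $1$.
\end{proof}

\section{The Wall obstruction}\label{sec:wall}
\subsection{Fibering over a lens space}
Fix a splitting datum $(V,\zeta,a)$ at $p$, and put $R=\Zp\pi$.

\begin{cons}\label{operators}
The covering $\tX\times S(V)\to E$ defines a local system of free $R$-modules of rank one on $E$. Let $\cM\in\Fun(L,\Perf(R))$ be its homology along the fibers of $E\to L$. The stalks of $\cM$ are $C_*(\tX;\Zp)\otimes_{\Zp H}R$, which is perfect because $\tX/H$ is finitely dominated. We have
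\[
L_\sharp\cM\simeq C_*(\tX\times S(V);\Zp).
\]
Cap product with $\zeta$ is an endomorphism $\xi$ of $\cM$ of degree $-N$. The product on $\tX$ defines a map
\[
\nu\colon\tX\times E\to E,\qquad\nu(u,[v,s])=[u\cdot v,s],
\]
which lies over $L$ and is compatible with the covering. So $\nu_*(a\times-)$ is an endomorphism $\alpha$ of $\cM$ of degree $N$.
\end{cons}

We regard $\alpha$ and $\xi$ as elements of the graded ring of homotopy classes of endomorphisms of $\cM$. This ring vanishes in large degrees, since $L$ is finite and the stalks are perfect. In particular $\alpha$ is nilpotent. As the product is not associative, we cannot expect $\alpha^2$ to be zero.

\begin{lem}\label{clifford}
We have $\xi\alpha+\alpha\xi=1$. There is an idempotent $\varepsilon$ of $\cM$, given by a polynomial in $\alpha\xi$ without constant term, such that
\[
\alpha(1-\varepsilon)=\varepsilon\alpha,\qquad\xi\varepsilon=(1-\varepsilon)\xi,
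\]
and $\varepsilon-\alpha\xi$ is nilpotent. If $\cF$ is the image of $1-\varepsilon$, then $\cM\simeq\cF\oplus\cF[N]$.
\end{lem}

\begin{proof}
By naturality, $\xi\alpha=\nu_*\bigl(\nu^*\zeta\cap(a\times-)\bigr)$. The class $a$ is primitive, so this cap product is a sum of two terms. One is $(-1)^Na\times(\zeta\cap-)$, because $\nu$ restricts to the identity on $1\times E$. The other is $1\times\bigl((\nu^*\zeta/a)\cap-\bigr)$. The slant product $\nu^*\zeta/a$ lies in $H^0(E;\Zp)$, and equals $\langle\zeta,a\rangle=1$ because the unit is also a right unit. Hence $\xi\alpha=-\alpha\xi+1$.

It follows that $\alpha^2$ commutes with $\xi$. Put $u=\alpha\xi$. Then $u(1-u)=\alpha^2\xi^2$, so $u^k(1-u)^k=0$ for some $k\geq1$. Choose $f\in\Z[t]$ with $f\equiv0$ modulo $t^k$ and $f\equiv1$ modulo $(1-t)^k$, and put $\varepsilon=f(u)$. This is an idempotent, $\varepsilon-u$ is nilpotent, and $f(1-u)=1-\varepsilon$. The identities $\alpha(1-u)=u\alpha$ and $\xi u=(1-u)\xi$ give the displayed relations.

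Thus $\alpha$ and $\xi$ exchange the images of $\varepsilon$ and $1-\varepsilon$. Their composites are $u$ on the first image and $1-u$ on the second. Both are unipotent, so $\alpha$ is an equivalence from $\cF[N]$ to the image of $\varepsilon$.
\end{proof}

Together with Proposition~\ref{datum}, the next result proves Theorem~\ref{C}.

\begin{prop}\label{fibering}
The composite
\[
L_\sharp\cF\to L_\sharp\cM\simeq C_*(\tX\times S(V);\Zp)\xrightarrow{\pr}C_*(\tX;\Zp)
\]
is an equivalence of $R$-complexes.
\end{prop}

\begin{proof}
Both sides are perfect over $\Zp$. So we may forget the action of $\pi$ and check the claim on homology with coefficients in $\Fp$. By Lemma~\ref{clifford}, the image of $1-\varepsilon$ on $H_*(\tX\times S^N)$ has half the total dimension, which is the dimension of $H_*(\tX)$. It is therefore enough to prove surjectivity.

On $\tX\times S^N$ we have $\zeta=z\times1+1\times w$, where $w$ generates $H^N(S^N)$. Let $\iota\colon H_*(\tX)\to H_*(\tX\times S^N)$ be the cross product with the class dual to $w$. Then $\pr\circ\xi\circ\iota$ is an automorphism, as it equals $\pm\id$ in each degree. Moreover $\xi^2$ is cap product with $z^2$. This operator is nilpotent and commutes with $\pr$, $\iota$, $\alpha$ and $\xi$.

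Write $\varepsilon=g(u)u$ for a polynomial $g$, so that $\varepsilon\xi=g(u)\alpha\xi^2$. Then
\[
\pr\circ(1-\varepsilon)\xi\circ\iota=\pr\circ\xi\circ\iota-\bigl(\pr\circ g(u)\alpha\circ\iota\bigr)\circ(z^2\cap-).
\]
The second term is nilpotent, and it preserves degrees. So the left-hand side is invertible, and $\pr$ is surjective on the image of $1-\varepsilon$.
\end{proof}

\subsection{A rational generator}
Since $\chi(L)=0$, Proposition~\ref{fibering} trivializes the class of $C_*(\tX;\Zp)$ for each $p$. The point is to show that these trivializations agree rationally. We begin by describing their common value, using a simple observation.

\begin{lem}\label{twonull}
Let $k$ be a field and $\Phi\colon\mathcal A\to\Perf(k)$ an exact functor of stable $\infty$-categories. If $P\in\mathcal A$ has class zero in $K_0(\mathcal A)$, then any two nullhomotopies of the map of spectra $K(\Phi)$ give the same trivialization of $\Phi(P)$.
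\end{lem}

\begin{proof}
Their difference is a map $K(\mathcal A)\to\Omega K(k)$. The two trivializations differ by the value at $[P]$ of the induced homomorphism $K_0(\mathcal A)\to K_1(k)$.
\end{proof}

For the rest of this section, assume that $X$ has rank at least two. Let $x\in H^N(X;\Q)$ be an indecomposable class. Under cap product, $H_*(X;\Q)$ is free over the exterior algebra $\Lambda(x)$. So we can choose an isomorphism of $\Lambda(x)$-modules
\[
H_*(X;\Q)\cong\Lambda_x\otimes A,\qquad\Lambda_x=\Q\oplus\Q[N].
\]
The Poincar\'e polynomial of $X$ vanishes to order at least two at $-1$, so $\chi(A)=0$. The functor $\Lambda_x\otimes-$ on $\Perf(\Q)$ induces a nullhomotopic map on K-theory. Any nullhomotopy gives a trivialization $t(x)$ of $C_*(X;\Q)$.

\begin{lem}\label{canonical}
The trivialization $t(x)$ is independent of all choices, including that of $x$.
\end{lem}

\begin{proof}
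It does not depend on the nullhomotopy, by Lemma~\ref{twonull}. It does not depend on the isomorphism either: a $\Lambda(x)$-linear automorphism of $\Lambda_x\otimes A$ is triangular, with the same diagonal block on $A$ and on $A[N]$, so its graded determinant is $1$.

Let $x$ and $x'$ be linearly independent modulo decomposables. Then $H_*(X;\Q)\cong\Lambda_x\otimes\Lambda_{x'}\otimes A'$ as a module over $\Lambda(x,x')$. Choose paths $\gamma$ from $[\Lambda_x]$ to $0$ and $\gamma'$ from $[\Lambda_{x'}]$ to $0$. Using the product on $K(\Q)$, we obtain a square $\gamma\cdot\gamma'\cdot[A']$. Two of its sides are $t(x)$ and $t(x')$, and the other two are constant at $0$. Hence $t(x)=t(x')$. If $x$ and $x'$ are dependent modulo decomposables, compare both with a third generator.
\end{proof}

\begin{defn}
Put $C=C_*(\tX;\Z)\in\Perf(\Z\pi)$. The ring $\Q\pi$ is the product of $\Q$ and a number of cyclotomic fields. Over the factor $\Q$, the complex $C$ becomes $C_*(X;\Q)$, which we trivialize by $t(x)$. Over the other factors it becomes acyclic, because $\pi$ acts trivially on $H_*(\tX)$, and we use the canonical trivialization. The resulting generator
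\[
\vartheta\in\det(C)\otimes\Q
\]
is the \emph{canonical generator} of $X$.
\end{defn}

This definition does not use the product on $X$, so $\vartheta$ is preserved by all homotopy equivalences.

\begin{thm}\label{integral}
The element $\vartheta$ lies in $\det C$ and generates it as a $\Z\pi$-module.
\end{thm}

\begin{proof}
A lattice is the intersection of its localizations. So it suffices to show, for each prime $p$, that $\vartheta$ generates $\det(C)\otimes\Zp$. Choose a splitting datum at $p$, and let $L$ and $\cF$ be as in Proposition~\ref{fibering}.

Fix a finite cell structure on $L$. For any ring $R'$, the skeletal filtration and additivity identify the map on K-theory induced by
\[
L_\sharp\colon\Fun(L,\Perf(R'))\to\Perf(R')
\]
with the alternating sum, over the cells, of evaluation at a base point. Since $\chi(L)=0$, we can pair the even cells with the odd cells. This gives a nullhomotopy $s$ of the map, natural in $R'$. In particular we obtain a trivialization $s(\cF)$ of $L_\sharp\cF\simeq C\otimes\Zp$ over $R=\Zp\pi$, and thus a generator of $\det(C)\otimes\Zp$. We claim that this generator is $\vartheta$. It is enough to check this after base change along each character $\lambda\colon\pi\to\CC^\times$. We indicate base change by a subscript.

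\emph{The nontrivial characters.} Let $\lambda\neq1$. Let $\mathcal A\subset\Fun(L,\Perf(\CC))$ be the kernel of $L_\sharp$. The restriction of $L_\sharp$ to $\mathcal A$ has two nullhomotopies in K-theory, namely $s$ and the one given by acyclicity. By Lemma~\ref{twonull}, it suffices to show that $\cF_\lambda$ has class zero in $K_0(\mathcal A)$.

If $\lambda$ is nontrivial on $H$, then $\cM_\lambda=0$, and there is nothing to prove. Otherwise $\lambda$ defines a rank one local system $\CC_\lambda$ on $L$, which lies in $\mathcal A$, and the homology local system of $\cM_\lambda$ is $H_*(\tX;\CC)\otimes\CC_\lambda$. So the homology of the summand $\cF_\lambda$ is $A\otimes\CC_\lambda$ for a graded vector space $A$. By Lemma~\ref{clifford}, the Poincar\'e polynomial of $A$ is that of $X$ divided by $1+t^N$. Hence $\chi(A)=0$. The Postnikov filtration now gives
\[
[\cF_\lambda]=\chi(A)\,[\CC_\lambda]=0\quad\text{in }K_0(\mathcal A).
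\]

\emph{The trivial character.} Here we can work over $\Q$. The map $E\to X\times L$ is a rational homology equivalence on the fibers over $L$. So $\cM_1$ is the constant local system with value $H_*(X;\Q)$. Let $A\subset H_*(X;\Q)$ be the stalk of $\cF_1$ at the base point. The composite $\underline A\to\cM_1\to\cF_1$ out of the constant local system is an equivalence at that point, hence everywhere. As before, $\chi(A)=0$. We obtain
\[
H_*(L_\sharp\cF_1)\cong H_*(L;\Q)\otimes A ,
\]
and $s(\cF_1)$ comes from a nullhomotopy for the functor $H_*(L;\Q)\otimes-$.

Write $\zeta=x-\omega$ with $x\in H^N(X;\Q)$ and $\omega\in H^N(L;\Q)$. The class $\omega$ is nonzero, since $\zeta$ is nonzero on the sphere $S(V)$. The class $x$ is indecomposable, since it pairs nontrivially with the primitive class $a$. On $H_*(E;\Q)$ we have $\xi^2=0$. So $\alpha\xi$ is idempotent there and equals $\varepsilon$, and $\xi$ vanishes on the image of $1-\varepsilon=\xi\alpha$. In other words, cap product with $x$ and cap product with $\omega$ agree on $H_*(L_\sharp\cF_1)$.

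The projection to $X$ commutes with cap product with $x$. Therefore the equivalence of Proposition~\ref{fibering} induces an isomorphism
\[
H_*(L;\Q)\otimes A\cong H_*(X;\Q)
\]
under which the action of $\omega$ on the first factor becomes the action of $x$. This is a decomposition of the kind used to define $t(x)$. Thus $s(\cF_1)=t(x)$, which by Lemma~\ref{canonical} is the component of $\vartheta$ at the trivial character.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
\begin{proof}[Proof of Theorem~\ref{A}]
By the splitting $X\simeq T^k\times X'$ of Section~\ref{sec:conv}, we may assume that $\pi$ is finite.

If the rank is zero, then $\tX$ is contractible by Theorem~\ref{LK}(i), and so is $X$. If the rank is one, then by a theorem of Browder \cite{Browder63b}, $X$ is homotopy equivalent to $S^3$, $S^7$, $\mathbb RP^3$ or $\mathbb RP^7$.

If the rank is at least two, then $\det C$ is free by Theorem~\ref{integral}. The ring $\Z\pi$ is commutative and noetherian of dimension one, with connected spectrum. So the determinant is an isomorphism $\widetilde K_0(\Z\pi)\to\operatorname{Pic}(\Z\pi)$. It takes $w(X)=[C]$ to $\det C$. Hence $w(X)=0$, and $X$ is finite by \cite{Wall65}.
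\end{proof}

\section{Whitehead torsion and manifolds}\label{sec:manifolds}
\subsection{Balanced models}
Let $\pi$ be finite and let $X$ have rank at least two. The cells of a finite complex $X_0\simeq X$ determine a generator of $\det C$ up to multiplication by $\pm\pi$.

\begin{defn}\label{balanced}
The complex $X_0$ is \emph{balanced} if this generator is $\vartheta$, up to $\pm\pi$.
\end{defn}

In particular, the Reidemeister torsion of a balanced complex at each nontrivial character is a root of unity.

\begin{proof}[Proof of Theorem~\ref{B}(i)]
Choose a finite model by Theorem~\ref{A}. By Theorem~\ref{integral}, its cellular generator is $\delta\vartheta$ for a unit $\delta\in\Z\pi$. Every element of the Whitehead group is the torsion of a homotopy equivalence of finite complexes. So we can change the model to remove $\delta$.

A homotopy equivalence between balanced models preserves $\vartheta$. The determinant of its torsion therefore lies in $\pm\pi$, which means that the torsion lies in $SK_1(\Z\pi)$. This group is finite, and it vanishes when $\pi$ is cyclic \cite{Oliver}.
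\end{proof}

\subsection{Recollection on surgery}
A finite H-space is an orientable Poincar\'e complex with trivial Spivak fibration \cite{Browder61,BS}; see also \cite{BKNP}. An oriented Poincar\'e complex with finite fundamental group is \emph{weakly simple} if the torsion of its duality map lies in $SK_1(\Z\pi)$. Surgery obstructions over such a complex lie in Wall's groups $L'_d(\Z\pi)$. We use the following calculation, for the trivial orientation character.

\begin{fact}[{Wall \cite{Wall76}; see also \cite{HT}}]\label{Lgroups}
Let $\pi$ be a finite abelian group with cyclic Sylow $2$-subgroup. The kernel of the multisignature on $L'_d(\Z\pi)$, understood as the whole group for odd $d$, is as follows.
\begin{enumerate}[label=(\roman*)]
\item It is zero if $d\equiv0,1\pmod4$, or if $d\equiv3\pmod 4$ and $|\pi|$ is odd.
\item If $d\equiv2\pmod4$, it is the image of $L_d(\Z)=\Z/2$.
\item If $d\equiv3\pmod4$ and $|\pi|$ is even, it is the image of $L_d(\Z[\Z])=\Z/2$, where $1\in\Z$ is sent to a generator of the Sylow $2$-subgroup.
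\end{enumerate}
\end{fact}

\subsection{The surgery obstruction of an H-space}
\begin{lem}\label{weaklysimple}
A balanced model is weakly simple.
\end{lem}

\begin{proof}
Let $\delta\in(\Z\pi)^\times$ be the determinant of the torsion of the duality map. At the trivial character $\delta$ is a unit of $\Z$. At any other character, the chain complex and its dual are acyclic, and $\delta$ is up to sign the ratio of their Reidemeister torsions. Both torsions are roots of unity. So $\delta$ has finite order, and $\delta\in\pm\pi$ by Higman's theorem on units of abelian group rings.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}(ii)]
As in the proof of Theorem~\ref{A}, we may assume that $\pi$ is finite and that the rank is at least two. The formal dimension $d$ of $X$ is then at least $6$. Replace $X$ by a balanced model. Since the Spivak fibration is trivial, there is a degree one normal map $M\to X$ from a closed stably parallelizable manifold. By Lemma~\ref{weaklysimple}, its surgery obstruction $\sigma$ lies in $L'_d(\Z\pi)$.

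For even $d$, the multisignature of $\sigma$ is the difference of those of $M$ and $X$. That of $M$ is a multiple of the regular representation by the $G$-signature theorem, and it is zero because $M$ is stably parallelizable. That of $X$ is zero as well. Indeed, $\pi$ acts trivially on the exterior algebra $H^*(\tX;\Q)$, and the ideal generated by one generator is a Lagrangian for the cup product pairing.

So $\sigma$ lies in the group described in Fact~\ref{Lgroups}. In case (i) it is zero. In the other two cases, recall that the topological normal invariant can be changed by any element of $H_d(X;\mathbb L\langle1\rangle)$, and that this changes $\sigma$ by the image of that element under assembly \cite{Ranicki}. Classes supported on a point realize the image of $L_d(\Z)$. Classes supported on a loop realize the image of $L_d(\Z[\Z])$. We can therefore arrange that $\sigma=0$, and surgery produces a closed topological manifold homotopy equivalent to $X$.
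\end{proof}

\begin{rmk}
In case (i) of Fact~\ref{Lgroups} the normal invariant is left unchanged. The manifold can then be taken to be smooth and stably parallelizable.
\end{rmk}

\end{document}
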